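\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\tree}{\mathcal T}
\newcommand{\NF}{\mathcal N_F}
\newcommand{\cP}{\mathcal P}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{Co-amenable Subgroups of Coloured Neretin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
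\maketitle

\begin{abstract}
We show that a closed subgroup of a coloured Neretin group is co-amenable only if it contains the commutator subgroup, and that the remaining homogeneous spaces have a uniform spectral gap. This strengthens the absence of lattices, and it holds for every local action. The proof also shows that every amenable action of Thompson's group $V$ on a set has a fixed point.
\end{abstract}

\section{Introduction}

Bader, Caprace, Gelander and Mozes \cite{bcgm} proved that the group of almost automorphisms of a regular tree, introduced by Neretin \cite{ner}, has no lattice. Lederle \cite{led} extended this to a larger family. Let $d\geq2$, let $D=\{0,\dots,d\}$ and let $F\leq\Sym(D)$. The \emph{coloured Neretin group} $\NF$ consists of the homeomorphisms of the boundary of the $(d+1)$-regular tree which locally agree with elements of the Burger--Mozes group $U(F)$. It is totally disconnected and locally compact, and it is discrete exactly when $F$ acts freely on $D$.

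The main theorem of \cite{led} says that $\NF$ is compactly generated, that its commutator subgroup $D(\NF)$ is open, simple and of finite index, and that $\NF$ has no lattice if $F$ is a Young subgroup with fewer than $d$ orbits. Zheng \cite{zhe} then proved that, for all $F$, an ergodic invariant random subgroup of $\NF$ is trivial or almost surely contains $D(\NF)$. Hence no non-discrete $\NF$ has a lattice.

These theorems exclude countably additive invariant probability measures on homogeneous spaces. Here we exclude finitely additive ones.

\begin{definition}[Eymard \cite{eym}]
A closed subgroup $H$ of a locally compact group $G$ is \emph{co-amenable} if there is a $G$-invariant mean on $L^\infty(G/H)$.
\end{definition}

Lattices are co-amenable, but so are many discrete subgroups of infinite covolume, for instance the commutator subgroup of a lattice in $\mathrm{SL}_2(\mathbb R)$ which is free. Averaging the conjugates of a co-amenable subgroup produces an invariant random subgroup. That random subgroup may be trivial, so Zheng's theorem does not decide which subgroups are co-amenable.

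Our main result settles this question. It is a special case of Theorem \ref{thm:general}. We write $\|\cdot\|$ for the total variation norm of a measure.

\begin{theorem}\label{thm:main}
For every subgroup $F\leq\Sym(D)$ the following hold.
\begin{itemize}
\item[a)] A closed subgroup of $\NF$ is co-amenable if and only if it contains $D(\NF)$.
\item[b)] There are a finite set $S\subset\NF$ and $\varepsilon>0$ such that
\[
\sum_{s\in S}\|s\mu-\mu\|\geq\varepsilon
\]
for every closed subgroup $H$ not containing $D(\NF)$ and every Borel probability measure $\mu$ on $\NF/H$. In particular, the quasi-regular representations on these spaces have a uniform spectral gap.
\item[c)] If $F$ does not act freely, then no discrete subgroup of $\NF$ is co-amenable.
\end{itemize}
Consequently, the compactly generated simple group $D(\NF)$ has no proper closed co-amenable subgroup.
\end{theorem}

Theorem \ref{thm:general} also covers the groups of Caprace and De Medts \cite{cdm} and the topological full groups of shifts of finite type studied by Matui \cite{mat}. We are not aware of an earlier proof even of the following discrete case.

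\begin{corollary}\label{cor:thompson}
If a Higman--Thompson group $V_{d,k}$ acts on a set and preserves a mean, then $D(V_{d,k})$ fixes a point. In particular, every amenable action of Thompson's group $V_{2,1}$ has a fixed point.
\end{corollary}

This is the fixed point property of Glasner and Monod \cite{gm}. In Cornulier's terminology \cite{cor}, the groups $V_{d,k}$ have Property FM. The usual source of this property is Kazhdan's property (T), whereas $V_{2,1}$ has the Haagerup property \cite{far}. Thompson's group is also sofic \cite{cjm}, and the corollary shows that its sofic approximations cannot come from F\o lner sets of genuine actions.

The proof does not use the known results on lattices or on invariant random subgroups, so it reproves the absence of lattices. It does borrow two ideas from that literature. The use of cycles of prime length and Jordan's theorem in Lemma \ref{lem:perm} comes from the treatment of cocompact lattices in \cite{bcgm,led}. The proof ends with the classical double commutator argument, whose version for random subgroups is central in \cite{zhe}. Comparing a piece of a tree with its subpieces under an invariant mean, as we do in Lemma \ref{lem:mass}, is in the spirit of Moore's work on idempotent means \cite{moo} and of the proof that Thompson's group $F$ is non-amenable \cite{oai}. We use no result from these two papers.

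Our argument is by contradiction and gives no value for $\varepsilon$. We leave open the following questions.

\begin{question}
For a natural choice of $S$, what is the best $\varepsilon$ in Theorem \ref{thm:main}, and which subgroups come closest to attaining it?
\end{question}

\begin{question}
Regard a non-discrete $\NF$ as an abstract group. Does it have an amenable action on a set without finite orbits?
\end{question}

\subsection{Organization of the paper}

Section 2 introduces the class of groups to which the proof applies. In Section 3 we state the general theorem and reduce it to two propositions on the stabilizer of a random point. These are proved in Sections 4 and 5, which are independent of each other.

\section{Preliminaries and basic results}

\subsection{Almost automorphisms}

Let $I$ be a finite set of \emph{types}, one of which is called $0$. For each $i\in I$ fix a set $\Sigma_i$ with $2\leq|\Sigma_i|\leq d$, a type for each element of $\Sigma_i$, and a subgroup $F_i\leq\Sym(\Sigma_i)$ preserving types. Let $M_{ij}$ be the number of elements of type $j$ in $\Sigma_i$. We assume that the matrix $M$ is irreducible.

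Let $\tree_i$ be the rooted tree whose root has type $i$ and in which the children of a vertex of type $j$ are indexed by $\Sigma_j$, with the corresponding types. Let $U_i$ be the compact group of type-preserving automorphisms of $\tree_i$ whose local action at each vertex of type $j$ lies in $F_j$. Note that only primes at most $d$ divide the order of a finite continuous quotient of a closed subgroup of a finite product of groups $U_i$.

\paragraph{Cones.}
Let $X$ be the boundary of a non-empty finite forest of copies of the trees $\tree_i$. A \emph{cone} is the set of boundary points below a vertex. A cone of type $i$ is canonically identified with $\partial\tree_i$. Under these identifications, a map between two cones of type $i$ is \emph{canonical} if it is the identity, and \emph{admissible} if it belongs to $U_i$.

The subcones of a cone $C$ have a \emph{level} in $C$, and those of level one are its children. By the Perron--Frobenius theorem, every type occurs at infinitely many levels. Moreover, given $r$, the following holds for all large $\ell$:
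\begin{equation}\label{eq:pf}
\text{\parbox{0.8\textwidth}{a type which occurs at level $\ell$ of $C$ occurs there at least $r$ times inside each child of $C$.}}
\end{equation}

\begin{definition}
A \emph{diagram} for a homeomorphism $g$ of $X$ is a triple $(\cP,\cP',\beta)$, where $\cP,\cP'$ are partitions of $X$ into cones, $\beta\colon\cP\to\cP'$ is a bijection, and $g$ maps each $C\in\cP$ admissibly onto $\beta(C)$. Its \emph{size} is $|\cP|$. It is \emph{canonical} if all these maps are canonical. We denote by $G$ the group of homeomorphisms having a diagram, and by $V\leq G$ the countable group of those having a canonical diagram.
\end{definition}

For a cone $C$ let $U_C\leq G$ be the group of elements which are admissible on $C$ and trivial elsewhere. We give $G$ the group topology in which the groups $U_\cP=\prod_{C\in\cP}U_C$ are compact, open, and form a neighbourhood basis of the identity. The subgroup $V$ is dense: if $(\cP,\cP',\beta)$ is a diagram for $g$, then the element of $V$ with this canonical diagram lies in $gU_\cP$, and $\cP$ can be taken arbitrarily fine.

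For a non-empty clopen set $A\subset X$ we write $A^c=X\setminus A$, and $G_A$ and $V_A$ for the subgroups of elements which are trivial on $A^c$. These are the groups $G$ and $V$ with $X$ replaced by $A$. The subgroup $G_A\times G_{A^c}$ is open in $G$.

\begin{example}\label{ex:coloured}
The group $\NF$ is of this form. Take for $I$ the set of $F$-orbits in $D$. Choose a colour $\chi_i$ in each orbit $i$, put $\Sigma_i=D\setminus\{\chi_i\}$, and let $F_i$ be the stabilizer of $\chi_i$. For each $\chi\in i$ choose $f_\chi\in F$ with $f_\chi(\chi)=\chi_i$. If the parent edge of a vertex has colour $\chi$, index its children by $\Sigma_i$ by applying $f_\chi$ to their colours. The admissible maps between cones are then exactly the restrictions of elements of $U(F)$ that carry one rooted subtree onto the other. So $G=\NF$ as a topological group; compare \cite[Section 3.4]{led}.

With a single type we obtain the groups of \cite{cdm}. If in addition $F_0$ is trivial, then $G=V$ is a Higman--Thompson group.
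\end{example}

\subsection{The discrete subgroup}

The group $V$ is the topological full group of the groupoid of an irreducible one-sided shift of finite type, reduced to a clopen set. We use the following result.

\begin{theorem}[{\cite[Theorem 4.16 and Section 6]{mat}}]\label{thm:matui}
The groups $V$ and $D(V)$ are finitely generated, and $D(V)$ is non-abelian simple.
\end{theorem}

A \emph{$3$-cycle} is an element of $V$ which permutes three disjoint cones of type $0$ cyclically by canonical maps and is trivial elsewhere. It is a commutator. By Theorem \ref{thm:matui}, the group $D(V)$ is generated by finitely many $V$-conjugates of any given $3$-cycle.

\begin{definition}
A tuple of cones is \emph{separated} if the cones are pairwise disjoint and do not cover $X$.
\end{definition}

\begin{lemma}\label{lem:trans}
Let $(C_1,\dots,C_r)$ and $(C_1',\dots,C_r')$ be separated tuples with the same types. Then some $v\in V$ maps each $C_j$ canonically onto $C_j'$. In particular, every clopen set other than $X$ can be mapped into any given cone by an element of $V$.
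\end{lemma}

\begin{proof}
If all $2r$ cones are disjoint, exchange each $C_j$ with $C_j'$. In general, choose disjoint cones $E$ and $E'$ which avoid the first and the second tuple respectively. Choose tuples of the same types inside $E$ and inside $E'$, and compose three exchanges. For the last statement, partition the clopen set into cones.
\end{proof}

\section{No co-amenable subgroups}

This section derives the following theorem from two propositions.

\begin{theorem}\label{thm:general}
There are a finite set $S\subset V$ and $\varepsilon>0$ such that
\[
\sum_{s\in S}\|s\mu-\mu\|\geq\varepsilon
\]
for every closed subgroup $H\leq G$ not containing $D(G)$ and every Borel probability measure $\mu$ on $G/H$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:thompson}]
The inequality in b) follows from Example \ref{ex:coloured}. Let $\pi$ be the quasi-regular representation on $L^2(G/H,\nu)$ and let $\xi$ be a unit vector. Then $\mu=|\xi|^2\nu$ satisfies $\|s\mu-\mu\|\leq2\|\pi(s)\xi-\xi\|_2$, which gives the spectral gap.

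By Day's convexity argument, an invariant mean on $L^\infty(G/H)$ yields probability measures for which $\sum_{s\in S}\|s\mu-\mu\|$ is arbitrarily small. So a co-amenable subgroup contains $D(\NF)$. The converse holds because $D(\NF)$ has finite index, and a) follows. If $F$ does not act freely, then the open subgroup $D(\NF)$ is not discrete, which gives c). A co-amenable subgroup of $D(\NF)$ is co-amenable in $\NF$, which gives the last assertion.

For the corollary, suppose $G=V$ acts on a set and $D(V)$ fixes no point. Summing over the orbits shows that the inequality holds for every probability measure on the set. By Day's argument there is no invariant mean. Finally, $V_{2,1}$ is perfect.
\end{proof}

\begin{notation}
Until the end of the paper we assume that Theorem \ref{thm:general} is false. Since $V$ is countable, there are then closed subgroups $H_n$ not containing $D(G)$ and probability measures $\mu_n$ on $Y_n=G/H_n$ such that
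\begin{equation}\label{eq:inv}
\|v\mu_n-\mu_n\|\longrightarrow0\qquad\text{for every }v\in V.
\end{equation}
We let $y\in Y_n$ be a random point with law $\mu_n$ and write $\PP$ and $\EE$ for probability and expectation. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

Fix a cone $B\neq X$ of type $0$. Let $H_y$ be the stabilizer of $y$ in $G$, and let $K_y$ be the closure of the projection of $H_y\cap(G_B\times G_{B^c})$ to $G_B$. Thus $K_{gy}=gK_yg^{-1}$ for $g\in G_B$.
\end{notation}

An open subgroup of $G$ has countably many orbits in $Y_n$, all of them clopen. For $g\in G_B$, we have $g\in K_y$ if and only if $gy\in(Q\times G_{B^c})y$ for all $Q$ in a neighbourhood basis of compact open subgroups of $G_B$. It follows that all the events below are Borel.

\begin{proposition}\label{prop:proj}
With high probability, $K_y$ contains $D(V_B)$.
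\end{proposition}

\begin{proposition}\label{prop:supp}
With high probability, $H_y\cap G_B\neq\{1\}$.
\end{proposition}

\begin{remark}[\emph{Strategy}]
The first proposition says that $H_y$ looks like an irreducible subgroup of the product $G_B\times G_{B^c}$. We prove it by measuring how much information about $y$ is visible in a cone. A cone carries essentially at least as much as its subcones, while disjoint cones are exchangeable, and together these facts force the information to be trivial. The second proposition rules out irreducibility. It rests on counting: an almost invariant measure forces $H_y$ to contain permutations of cones in such numbers that some of them have large prime order.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $y$ satisfy the conclusions of both propositions. The closed subgroup $N=H_y\cap G_B$ is normalized by $K_y$, hence by $D(V_B)$. Choose $h\in N$ and a cone $E\subset B$ with $hE\cap E=\emptyset$, and choose non-commuting $a,b\in D(V_E)$. The element $[a,h]=a\cdot ha^{-1}h^{-1}$ belongs to $N$. Its second factor is supported in $hE$, so it commutes with $a$ and $b$. Therefore
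\[
1\neq[a,b]=[[a,h],b]\in N\cap D(V_B).
\]
Since $D(V_B)$ is simple, $N$ contains $D(V_B)$.

Hence a fixed $3$-cycle $t\in V_B$ lies in $H_y$ with high probability. By \eqref{eq:inv}, so does each $V$-conjugate of $t$. Finitely many of these generate $D(V)$, so $D(V)\leq H_y$ with high probability. As $V$ is dense, the closure of $D(V)$ contains the normal subgroup $D(G)$. Thus $H_n$ contains $D(G)$ for large $n$, a contradiction.
\end{proof}

\section{Large projections}

The goal of this section is Proposition \ref{prop:proj}.

\subsection{Orbits of an open subgroup}

In this subsection all cones have type $0$ and are different from $X$.

\begin{notation}
Put $W=U_B\times G_{B^c}$. For a cone $C$ choose $v_C\in V$ mapping $C$ canonically onto $B$, with $v_B=1$. Define
\[
z_C(y)=Wv_Cy,
\]
an element of the countable set of $W$-orbits in $Y_n$.
\end{notation}

These random variables have three properties.
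\begin{itemize}
\item[(Z1)] If $g\in G$ maps $C$ admissibly onto $C'$, then $z_{C'}(gy)=z_C(y)$. Indeed, $v_{C'}gv_C^{-1}\in W$.
\item[(Z2)] For each $\ell$, the value $z_C(y)$ determines the multiset of the values $z_{C'}(y)$, where $C'$ runs through the subcones of $C$ of type $0$ and level $\ell$. Indeed, the fibres of $z_C$ are the orbits of $U_C\times G_{C^c}$, and this group permutes those subcones admissibly.
\item[(Z3)] For two separated $r$-tuples, the total variation distance between the laws of $(z_{C_1},\dots,z_{C_r})$ and $(z_{C_1'},\dots,z_{C_r'})$ tends to $0$. This follows from (Z1), Lemma \ref{lem:trans} and \eqref{eq:inv}.
\end{itemize}

\begin{notation}
For a function $\alpha$ from $Y_n$ to a countable set, put
\[
m[\alpha](y)=\mu_n\{y'\mid\alpha(y')=\alpha(y)\}.
\]
For two sequences of non-negative random variables we write $f\preceq f'$ if
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \PP(f'<\delta f)=0.
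\]
This relation is transitive.
\end{notation}

The next lemma says that, once $z_{B'}$ is known for a subcone $B'$, only a bounded amount of information remains in $z_B$.

\begin{lemma}\label{lem:mass}
For every cone $B'\subset B$ we have $m[z_{B'}]\preceq m[z_B,z_{B'}]$.
\end{lemma}

\begin{proof}
Let $p_C(y)=\mu_n(z_C(y))$ be the mass of the orbit $z_C(y)$. It is the probability that $z_B$ takes the value $z_C(y)$. Any two probability vectors $a,b$ satisfy
\[
\sum_{a(z)>2b(z)}a(z)\leq2\|a-b\|
\qquad\text{and}\qquad
\sum_{b(z)>2a(z)}a(z)\leq\|a-b\|.
\]
Applying this to the laws of $z_C$ and $z_B$, we get $p_C\preceq m[z_C]\preceq p_C$ from (Z3).

Let $C'\subset C$. By (Z2) there is a number $k$, independent of $n$, such that each value of $z_C$ is compatible with at most $k$ values of $z_{C'}$. So the event $m[z_C,z_{C'}]<\delta\,m[z_C]$ has probability at most $k\delta$. Hence
\begin{equation}\label{eq:nested}
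p_C\preceq m[z_C]\preceq m[z_C,z_{C'}]\leq m[z_{C'}]\preceq p_{C'}.
\end{equation}

Now let $(C,E)$ be a separated pair, and choose disjoint cones $C_1,\dots,C_r$ in $C$. If $p_E<\delta p_C$, then either $p_{C_j}<\delta p_C$ for some $j$, or $p_E<\min_jp_{C_j}$. At most one of the $r+1$ numbers $p_E,p_{C_1},\dots,p_{C_r}$ is strictly smaller than all the others. So by (Z3) the second alternative has probability at most $1/(r+1)+o(1)$. Using \eqref{eq:nested} for the first alternative, we obtain
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \PP(p_E<\delta p_C)\leq\frac1{r+1}.
\]
As $r$ is arbitrary, $p_C\preceq p_E$ for every separated pair $(C,E)$.

Finally choose $E$ such that $(B,E)$ is separated. Then
\[
m[z_{B'}]\preceq p_{B'}\preceq p_E\preceq p_B\preceq m[z_B,z_{B'}].\qedhere
\]
\end{proof}

We recall the Littlewood--Offord inequality in the form proved by Erd\H os \cite{erd}: for non-zero real numbers $x_1,\dots,x_k$, the proportion of subsets of $\{1,\dots,k\}$ with a given sum is at most $2^{-k}\binom{k}{\lfloor k/2\rfloor}\leq k^{-1/2}$.

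\begin{lemma}\label{lem:trivial}
For every separated pair $(C,E)$, we have $z_C=z_E$ with high probability.
\end{lemma}

\begin{proof}
Suppose not. By (Z3), after passing to a subsequence there is $\theta>0$ such that $\liminf_n\PP(z_C\neq z_E)\geq\theta$ for all separated pairs. Fix a cone $B'\subsetneq B$. Let
\[
R=\frac{m[z_B,z_{B'}]}{m[z_{B'}]}\in[0,1],
\]
with $R=0$ where the denominator vanishes. Thus $R$ is the conditional probability of the observed value of $z_B$ given the observed value of $z_{B'}$. By Lemma \ref{lem:mass} there is $\delta>0$ with $\limsup_n\PP(R<\delta)\leq\theta/4$.

Let $r$ be large. By \eqref{eq:pf} there are disjoint cones $C_1,\dots,C_r\subset B\setminus B'$ of a common level $\ell$ in $B$. Choose disjoint cones $E_1,\dots,E_r\subset B^c$. Let $\Theta\cong(\mathbb Z/2\mathbb Z)^r$ be the subgroup of $V$ generated by the canonical exchanges of $C_j$ and $E_j$. We regard its elements as subsets of $\{1,\dots,r\}$. By (Z1), the group $\Theta$ preserves $z_{B'}$. It also preserves the event $\Omega$ that $z_{C_j}\neq z_{E_j}$ for at least $\theta r/2$ indices $j$.

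The expected proportion of such indices is at least $\theta-o(1)$. So $\liminf_n\PP(\Omega)\geq\theta/2$, and
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\EE(R\cdot1_\Omega)\geq\delta\theta/4.
\end{equation}

Fix $y\in\Omega$, and choose an injective real function $\varphi$ on the set of $W$-orbits. The sum of $\varphi(z_C)$ over all cones $C$ of type $0$ and level $\ell$ in $B$ is determined by $z_B$, according to (Z2). Replacing $y$ by $\tau y$, where $\tau\in\Theta$, changes this sum by
\[
\sum_{j\in\tau}\bigl(\varphi(z_{E_j}(y))-\varphi(z_{C_j}(y))\bigr).
\]
By the Littlewood--Offord inequality, $z_B(\tau y)$ takes any given value for a proportion at most $\kappa=(\theta r/2)^{-1/2}$ of the elements $\tau$. All the points $\tau y$ have the same value of $z_{B'}$, and the conditional probabilities of the values of $z_B$ add up to one. Therefore
\[
\frac1{|\Theta|}\sum_{\tau\in\Theta}R(\tau y)\leq\kappa.
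\]
Integrating over $\Omega$ and using \eqref{eq:inv}, we find $\limsup_n\EE(R\cdot1_\Omega)\leq\kappa$. Since $\delta$ does not depend on $r$, this contradicts \eqref{eq:lower} for large $r$.
\end{proof}

\begin{corollary}\label{cor:factor}
With high probability, $G_B=U_BK_y$.
\end{corollary}

\begin{proof}
Let $v\in V_B$ and choose $E$ such that $(B,E)$ is separated. By Lemma \ref{lem:trivial}, \eqref{eq:inv} and (Z1), with high probability
\[
z_B(vy)=z_E(vy)=z_E(y)=z_B(y).
\]
This means $vy\in Wy$, which implies $v\in U_BK_y$.

Since $V_B$ is dense and finitely generated, $G_B$ has a compact symmetric generating set $L$ with $L=U_BLU_B$. It is covered by finitely many cosets $U_Bv$ with $v\in V_B$. So with high probability $L\subset U_BK_y$. In that case $LU_BK_y=LK_y\subset U_BK_y$, and hence $U_BK_y=G_B$.
\end{proof}

\subsection{Supplements of a compact open subgroup}

We use Jordan's theorem \cite[Theorem 13.9]{wie}: a primitive subgroup of $\Sym(Z)$ which contains a cycle of prime length $p\leq|Z|-3$ contains $\Alt(Z)$.

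\begin{lemma}\label{lem:perm}
Let $K\leq G_B$ be a closed subgroup with $G_B=U_BK$. Let $t_1,\dots,t_r\in V_B$ be $3$-cycles with disjoint supports, permuting cones of a common level in $B$. Then all but at most $|I|$ of them belong to $K$.
\end{lemma}

\begin{proof}
Let $\ell$ be large and let $L^j$ be the set of cones of type $j$ and level $\ell$ in $B$. Let $O_\ell\leq G_B$ be the group of elements permuting the cones of level $\ell$ admissibly. It maps onto $\mathfrak S=\prod_j\Sym(L^j)$, and the kernels $Q_\ell$ of these maps form a neighbourhood basis of the identity in $G_B$. Let $P$ and $\Gamma$ be the images of $U_B$ and $K\cap O_\ell$. Since $U_B\leq O_\ell$, we have $\mathfrak S=P\Gamma$. The index of $\Gamma$ therefore divides $|P|$, so $\Gamma$ contains a Sylow $p$-subgroup of $\mathfrak S$ for every prime $p>d$.

\emph{Step 1: For each non-empty $L^j$ there is a $\Gamma$-invariant set $Z^j\subset L^j$ with $|Z^j|>|L^j|/2$ and $\Alt(Z^j)\leq\Gamma$.}

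Fix a prime $p>d$ independently of $\ell$. The number $N=|L^j|$ is large by \eqref{eq:pf}. By Bertrand's postulate there is a prime $q$ with $N/2<q\leq N$, and we may assume $q\geq p+3$. The group $\Gamma$ contains a $q$-cycle $\gamma$ supported in $L^j$, as well as $\lfloor N/p\rfloor$ disjoint $p$-cycles supported in $L^j$. One of the latter, say $\gamma'$, meets the support of $\gamma$.

The group $\langle\gamma,\gamma'\rangle$ is transitive on the union $Z$ of the two supports. It is primitive, because its order is divisible by the prime $q>|Z|/2$. By Jordan's theorem it contains $\Alt(Z)$. Any two $\Gamma$-translates of $Z$ intersect, as $|Z|>N/2$. So their alternating groups generate $\Alt(Z^j)$, where $Z^j$ is their union.

\emph{Step 2: The set $L^j\setminus Z^j$ has at most one element.}

Let $k<N/2$ be its size. This set is $\Gamma$-invariant and $\mathfrak S=P\Gamma$, so $P$ is transitive on the $k$-subsets of $L^j$. The children of $B$ cut $L^j$ into $s\geq2$ parts, each with at least two elements by \eqref{eq:pf}, and $P$ permutes these parts. Hence all $k$-subsets meet the same number of parts, namely $\min(k,s)$. If $2\leq k\leq s$, this fails for a subset with two elements in one part. If $k>s$, it fails for a subset avoiding the smallest part. So $k\leq1$.

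\emph{Step 3: Conclusion.}

At most $|I|$ cones of level $\ell$ lie outside $\bigcup_jZ^j$. So the supports of all but at most $|I|$ of the $t_i$ contain none of them. Such a $t_i$ has odd order, so its image lies in $\prod_j\Alt(Z^j)\leq\Gamma$, and $K$ meets $t_iQ_\ell$. The same set of indices occurs for infinitely many $\ell$. Since $K$ is closed, it contains the corresponding elements $t_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
Let $t\in V_B$ be a $3$-cycle whose support is not all of $B$. By \eqref{eq:pf} and Lemma \ref{lem:trans}, applied inside $B$, for every $r$ there are $V_B$-conjugates $t_1,\dots,t_r$ of $t$ as in Lemma \ref{lem:perm}. By \eqref{eq:inv}, the probabilities $\PP(t_i\in K_y)$ differ from $\PP(t\in K_y)$ by $o(1)$. Corollary \ref{cor:factor} and Lemma \ref{lem:perm} now give
\[
\PP(t\in K_y)\geq1-\frac{|I|}{r}-o(1).
\]
So $t\in K_y$ with high probability. The same holds for each $V_B$-conjugate of $t$, and finitely many of these generate $D(V_B)$.
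\end{proof}

\section{Elements supported in a cone}

We now prove Proposition \ref{prop:supp}. In this section diagrams describe elements of $G_B$ and consist of partitions of $B$. We need two elementary facts about them.

First, a product of two elements with canonical diagrams of sizes $N_1$ and $N_2$ has a canonical diagram of size at most $N_1+N_2$. This is because the common refinement of two partitions into cones consists of cones from these partitions.

Second, $B$ has at most $4^N$ partitions into at most $N$ cones. Indeed, such a partition is the set of leaves of a subtree with at most $2N$ vertices, and a depth-first search encodes this subtree with one bit per vertex.

\begin{notation}
Fix a partition of $B^c$ into cones $C$, and let $Q'$ be the product of the corresponding groups $U_C$. Put $Q=U_B\times Q'$, a compact open subgroup of $G$.
\end{notation}

\begin{lemma}\label{lem:count}
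Let $Y'\subset Y_n$ be a union of $r$ orbits of $Q$ such that $H_y\cap G_B=\{1\}$ for all $y\in Y'$. Then at most $r^2\bigl(16\,(d!)^3\bigr)^N$ elements $g\in V_B$ have a canonical diagram of size at most $N$ and satisfy $gY'\cap Y'\neq\emptyset$.
\end{lemma}

\begin{proof}
Choose representatives of the $r$ orbits. For each such $g$ there are representatives $y,y'$ and elements $q,q'\in Q$ such that $\tilde g=q'gq$ maps $y$ to $y'$. We fix one of the $r^2$ pairs $(y,y')$ and count the corresponding elements $g$.

Transporting a canonical diagram of $g$ by $q$ and $q'$ gives a diagram $(\cP,\cP',\beta)$ of size at most $N$ for $\tilde g|_B$. The canonical diagram, and hence $g$, can be recovered from this one together with the restrictions of $q$ and $q'^{-1}$ to the finite subtrees with leaves $\cP$ and $\cP'$. There are at most $(d!)^{2N}$ possibilities for these restrictions and at most $16^N$ for $(\cP,\cP')$. It remains to show that at most $(d!)^N$ bijections $\beta$ occur for given $\cP$ and $\cP'$.

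Let $O_\cP\leq G_B$ be the compact group of elements permuting the cones of $\cP$ admissibly, and let
\[
\Delta=H_y\cap(O_\cP\times Q').
\]
If $\tilde g_1$ and $\tilde g_2$ give $\beta_1$ and $\beta_2$, then $\tilde g_1^{-1}\tilde g_2\in\Delta$ induces $\beta_1^{-1}\beta_2$. So the number of bijections is at most the order of the image of $\Delta$ in $\Sym(\cP)$.

Since $H_y\cap G_B$ is trivial, the projection to $Q'$ identifies the compact group $\Delta$ with a closed subgroup of $Q'$. Hence only primes $p\leq d$ divide the order of the image. This order also divides $N!$, in which each prime has exponent at most $N$. So it is at most $\prod_{p\leq d}p^N\leq(d!)^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:supp}]
The set of $y\in Y_n$ with $H_y\cap G_B=\{1\}$ is invariant under $G_B\times G_{B^c}$. Suppose that its measure stays bounded away from zero along a subsequence. We pass to that subsequence and replace $\mu_n$ by its normalized restriction to this set. Then \eqref{eq:inv} still holds for $v\in V_B$.

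\emph{Step 1: A wreath product.}

Choose five disjoint cones $E,A_1^\pm,A_2^\pm$ in $B$. By Lemma \ref{lem:trans} there are $a_1,a_2\in V_B$ with $a_i(B\setminus A_i^-)\subset A_i^+$. By the ping-pong lemma they freely generate a free group $\Phi$, and the sets $wE$, for $w\in\Phi$, are pairwise disjoint.

At any given level of $E$, let $m$ be the largest number of cones of one type. Let $\Lambda\cong\Sym(m)$ be the subgroup of $V_E$ permuting these $m$ cones canonically. Then $\langle\Lambda,\Phi\rangle$ is the wreath product $\Lambda\wr\Phi$.

Let $\sigma$ be the law of $\lambda a\lambda'$, where $\lambda,\lambda'\in\Lambda$ and $a\in\{a_1^{\pm1},a_2^{\pm1}\}$ are independent and uniformly distributed. This measure is symmetric. The chosen level has at most $|I|m$ cones. So there is a constant $c$, independent of the level, such that every element in the support of $\sigma$ has a canonical diagram of size at most $cm$. We choose the level so large that
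\begin{equation}\label{eq:m}
0.9\,(m!)^{1/100}>\bigl(16\,(d!)^3\bigr)^{cm}.
\end{equation}

\emph{Step 2: The random walk is spread out.}

Call $g\in\Lambda\wr\Phi$ \emph{short at time $k$} if its image in $\Phi$ has length less than $k/100$. Simple random walk on $\Phi$ has spectral radius $\sqrt3/2$, see \cite{kes}. So the short elements have total $\sigma^{*k}$-measure at most
\[
2\cdot3^{k/100}(\sqrt3/2)^k\leq2\cdot0.9^k.
\]
Given the path of the walk in $\Phi$, the coordinates in $\Lambda$ at the visited vertices are independent and uniform. If the endpoint is not short, at least $k/100$ vertices have been visited. Therefore
\begin{equation}\label{eq:spread}
\sigma^{*k}(g)\leq(m!)^{-k/100}\qquad\text{if $g$ is not short at time $k$.}
\end{equation}

\emph{Step 3: The random walk returns often.}

Let $\nu_n$ be a convex combination, with positive coefficients, of all $V_B$-translates of $\mu_n$. Let $\pi$ be the associated unitary Koopman representation of $V_B$ on $L^2(Y_n,\nu_n)$. The unit vector $\xi_n=(d\mu_n/d\nu_n)^{1/2}$ satisfies $\|\pi(g)\xi_n-\xi_n\|_2^2\leq\|g\mu_n-\mu_n\|$.

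Fix $n$ large, and truncate and normalize $\xi_n$. We obtain a non-negative unit vector $\xi$ with $\langle\pi(\sigma)\xi,\xi\rangle\geq0.95$ which vanishes outside a set $Y'$ as in Lemma \ref{lem:count}, made of $r$ orbits, say. The operator $\pi(\sigma)$ is self-adjoint. So for even $k$, the spectral theorem and Jensen's inequality give
\[
\sum_g\sigma^{*k}(g)\,\langle\pi(g)\xi,\xi\rangle=\langle\pi(\sigma)^k\xi,\xi\rangle\geq0.95^k.
\]
Each coefficient $\langle\pi(g)\xi,\xi\rangle$ is at most $1$, and it vanishes unless $gY'$ meets $Y'$.

For large even $k$ we have $0.95^k-2\cdot0.9^k\geq0.9^k$. By Step 2, the support of $\sigma^{*k}$ then contains at least $0.9^k(m!)^{k/100}$ elements $g$ with $gY'\cap Y'\neq\emptyset$. They all have canonical diagrams of size at most $cmk$. Lemma \ref{lem:count} yields
\[
0.9^k(m!)^{k/100}\leq r^2\bigl(16\,(d!)^3\bigr)^{cmk}.
\]
The number $r$ does not depend on $k$. Taking $k$-th roots and letting $k\to\infty$ contradicts \eqref{eq:m}.
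\end{proof}

\begin{thebibliography}{99}

\bibitem{bcgm} U. Bader, P.-E. Caprace, T. Gelander and S. Mozes, Simple groups without lattices, \emph{Bull. Lond. Math. Soc.} 44 (2012), 55--67.

\bibitem{cdm} P.-E. Caprace and T. De Medts, Simple locally compact groups acting on trees and their germs of automorphisms, \emph{Transform. Groups} 16 (2011), 375--411.

\bibitem{cjm} M. Chaudkhari, K. Juschenko and K. Muliarchyk, Thompson's groups are sofic, arXiv:2610.25415.

\bibitem{cor} Y. Cornulier, Irreducible lattices, invariant means, and commensurating actions, \emph{Math. Z.} 279 (2015), 1--26.

\bibitem{erd} P. Erd\H os, On a lemma of Littlewood and Offord, \emph{Bull. Amer. Math. Soc.} 51 (1945), 898--902.

\bibitem{eym} P. Eymard, \emph{Moyennes invariantes et repr\'esentations unitaires}, Lecture Notes in Mathematics 300, Springer, 1972.

\bibitem{far} D. Farley, Proper isometric actions of Thompson's groups on Hilbert space, \emph{Int. Math. Res. Not.} (2003), no.~45, 2409--2414.

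\bibitem{gm} Y. Glasner and N. Monod, Amenable actions, free products and a fixed point property, \emph{Bull. Lond. Math. Soc.} 39 (2007), 138--150.

\bibitem{kes} H. Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem{led} W. Lederle, Coloured Neretin groups, \emph{Groups Geom. Dyn.} 13 (2019), 467--510; arXiv:1701.03027.

\bibitem{mat} H. Matui, Topological full groups of one-sided shifts of finite type, \emph{J. Reine Angew. Math.} 705 (2015), 35--84.

\bibitem{moo} J. T. Moore, Nonexistence of idempotent means on free binary systems, \emph{Canad. Math. Bull.} 62 (2019), 577--581.

\bibitem{ner} Yu. A. Neretin, Combinatorial analogues of the group of diffeomorphisms of the circle, \emph{Izv. Ross. Akad. Nauk Ser. Mat.} 56 (1992), 1072--1085.

\bibitem{oai} OpenAI, Thompson's group $F$ is nonamenable, preprint, 2026, \texttt{github.com/openai/math}.

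\bibitem{wie} H. Wielandt, \emph{Finite permutation groups}, Academic Press, 1964.

\bibitem{zhe} T. Zheng, Neretin groups admit no non-trivial invariant random subgroups, arXiv:1905.07605.

\end{thebibliography}

\end{document}
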